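\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ob}{\overline{1}}
\newcommand{\dbb}{\overline{\partial}_{b}}
\newcommand{\Bb}{\overline{\Box}_{b}}
\newcommand{\dcr}{d^{c}_{\mathrm{CR}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[CR Paneitz operator and local embeddability]{The CR Paneitz operator and the local embedding problem in dimension three}
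\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lewy asked whether every strictly pseudoconvex CR three-manifold is locally a real hypersurface in $\C^{2}$, and Nirenberg showed that this is false. In this paper, we characterize the structures for which it is true: a CR three-manifold is embeddable near a point if and only if the CR Paneitz operator is nonnegative on functions supported near that point. More generally, with no compactness assumption, the operator is nonnegative if and only if every relatively compact open subset bounds a complex surface that is Stein outside a fiber of a map to the projective line. As applications, we obtain a compactness theorem for local embeddings and a removable singularity theorem.
\end{abstract}

\maketitle

\section{Introduction}

The local embedding problem, which goes back to Lewy~\cite{Lewy}, asks whether a smooth strictly pseudoconvex CR manifold is locally a real hypersurface in a complex Euclidean space. This is always so in dimension at least seven~\cite{Kuranishi,Akahori,Webster}. In dimension three, the problem is to find two independent solutions of a single first-order equation, and there are counterexamples~\cite{Nirenberg,JT}. Hence one would like to know which three-dimensional structures are locally embeddable. The Taylor series at a point cannot decide this, since a counterexample may agree with the sphere to infinite order. Known sufficient conditions include real analyticity, a transverse symmetry~\cite{BRT}, and a closed range property of Hsiao and Marinescu~\cite[Theorem 1.10]{HM} that involves the global Szeg\H{o} projection. Jacobowitz~\cite{Jacobowitz} has shown that a nowhere-vanishing closed section of the canonical bundle together with one suitable CR function is also enough. Trautman conjectured that the section alone suffices, but Curry~\cite{Curry} has recently disproved this. In this paper, we give a necessary and sufficient condition in terms of the CR Paneitz operator $P_{\theta}$.

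For an open subset $U$ of a strictly pseudoconvex CR three-manifold, let $\ind(U)$ be the supremum of the dimensions of subspaces of $C^{\infty}_{c}(U)$ on which the CR invariant Hermitian form
\[
	\int (P_{\theta} u) \overline{u} \, \theta \wedge d\theta
\]
is negative definite. We say that $P_{\theta}$ is \emph{nonnegative on $U$} if $\ind(U) = 0$.

\begin{theorem} \label{thm:local}
Let $(M, T^{1,0}M)$ be a smooth strictly pseudoconvex CR manifold of dimension three, and let $p \in M$. The following are equivalent.
\begin{enumerate}
\item[(a)] Some neighborhood of $p$ admits a smooth CR embedding into $\C^{2}$.
\item[(b)] The CR Paneitz operator is nonnegative on some neighborhood of $p$.
\item[(c)] $\ind(U) < \infty$ for some neighborhood $U$ of $p$.
\item[(d)] There are a neighborhood $U$ of $p$ and a constant $C$ such that
\begin{equation} \label{eq:main-estimate}
	\norm{\dbb u} \leq C \norm{\Box_{b} u}, \qquad u \in C^{\infty}_{c}(U).
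\end{equation}
\end{enumerate}
\end{theorem}

To our knowledge, this is the first intrinsic characterization of local embeddability in dimension three that does not presuppose any solution of the CR equations. Note that it yields a dichotomy: the index of a small neighborhood of $p$ is zero if $M$ is embeddable near $p$, and infinite otherwise.

The link between $P_{\theta}$ and embeddability was discovered for closed manifolds. Chanillo, Chiu, and Yang~\cite{CCY} have proved that a closed CR three-manifold with nonnegative CR Paneitz operator and positive CR Yamabe constant is embeddable. Takeuchi~\cite{Takeuchi} has proved the nonnegativity for all closed embeddable manifolds, and the implication from (a) to (b) is a direct consequence of his theorem. Infinitely many negative eigenvalues have been found on the Rossi sphere and on certain tori~\cite{Takeuchi2,HT}. The embedding theorem in~\cite{CCY} rests on the closed range of $\dbb$~\cite{Kohn86}. The nonnegativity on an open set does not supply this property, because multiplying by a cutoff function does not preserve orthogonality to CR functions.

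Let us sketch how we pass from (b) to (a). We start from the Bochner formula of~\cite{CCY}, which we apply to compactly supported functions to obtain \eqref{eq:main-estimate}. This estimate gives no bound for $u$ itself, and we do not use it to solve the equation $\dbb u = f$. Instead, we dualize it. For each compactly supported $(1,0)$-form $h$, we find a function $v$ with
\[
	\partial_{b}^{*}(h - \partial_{b} v) = 0, \qquad \norm{v} \leq C \norm{h}.
\]
The first equation says that $\theta \wedge (h - \partial_{b} v)$ is a closed section of the canonical bundle. We take for $h$ an approximate solution concentrated at $p$, as in the work of Boutet de Monvel~\cite{BdM}. A microlocal estimate of Kohn~\cite{Kohn85} then shows that $\partial_{b} v$ is smooth and small. Thus we obtain closed sections with prescribed one-jets, and their ratios give the embedding.

The same construction works on open sets of any size, and leads to a geometric description of the nonnegativity. An \emph{almost Stein filling} of a CR three-manifold $U$ consists of
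\begin{itemize}
\item a complex surface with boundary $\overline{X} = X \cup U$, which induces the given CR structure on $U$ and is strictly pseudoconvex along $U$;
\item a holomorphic map $G \colon X \to \CP^{1} = \C \cup \{\infty\}$ such that $G^{-1}(\C)$ is Stein and dense in $X$.
\end{itemize}
The complex structure is smooth up to $U$, and $\overline{X}$ is not required to be compact. If $X$ itself is Stein, then we may take $G = 0$.

\begin{theorem} \label{thm:global}
Let $(M, T^{1,0}M)$ be a strictly pseudoconvex CR manifold of dimension three, not necessarily compact. The following are equivalent.
\begin{enumerate}
\item[(a)] Every open set $U \Subset M$ has an almost Stein filling.
\item[(b)] The CR Paneitz operator is nonnegative on $M$.
\item[(c)] $\ind(U) < \infty$ for every open set $U \Subset M$.
\item[(d)] The estimate \eqref{eq:main-estimate} holds on every open set $U \Subset M$, with $C$ depending on $U$.
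\end{enumerate}
If these hold and $M$ admits a CR immersion into $\C^{2}$, then the fillings in {\rm (a)} can be chosen to be Stein.
\end{theorem}

In particular, for a non-closed strictly pseudoconvex hypersurface in $\C^{2}$, an intrinsic inequality decides whether its relatively compact pieces lie in boundaries of Stein surfaces. When $M$ is closed, (d) is the closed range condition, which is equivalent to embeddability~\cite{BdM,Kohn85,Kohn86}; so no hypothesis on the CR Yamabe constant is needed in that case. We do not know whether the fillings in (a) can be chosen to be Stein spaces in general.

Our criterion is closed under limits, and its proof is uniform. This has consequences that can be stated without $P_{\theta}$. Call a CR three-manifold \emph{extendable} if it is CR equivalent to an open subset of a closed embeddable strictly pseudoconvex CR three-manifold. The CR Paneitz operator of such a manifold is nonnegative by~\cite{Takeuchi}.

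\begin{theorem} \label{thm:compactness}
Let $(T^{1,0}_{j}M, \theta_{j})$ be strictly pseudoconvex pseudo-Hermitian structures on a three-manifold $M$ that converge in $C^{\infty}_{\mathrm{loc}}$ to a strictly pseudoconvex structure $(T^{1,0}M, \theta)$. Assume that each $(M, T^{1,0}_{j}M)$ is extendable, or more generally that each $P_{\theta_{j}}$ is nonnegative. Then every point has a neighborhood $V$, independent of $j$, that carries CR embeddings $F_{j} \colon (V, T^{1,0}_{j}M) \to \C^{2}$ for all large $j$. Moreover, a subsequence of $(F_{j})$ converges in $C^{\infty}(V)$ to a CR embedding of $(V, T^{1,0}M)$.
\end{theorem}

Nothing is assumed about the closed manifolds that contain $(M, T^{1,0}_{j}M)$; their topology and geometry may degenerate arbitrarily. This should be compared with the instability of global embeddings found by Catlin and Lempert~\cite{CL}. We cannot weaken the hypothesis to the local embeddability of each $T^{1,0}_{j}M$, since every smooth structure is locally a limit of real-analytic ones.

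We also show that isolated points are removable.

\begin{corollary} \label{cor:removable}
Let $(M, T^{1,0}M)$ be a strictly pseudoconvex CR manifold of dimension three, and let $p \in M$. Assume that every open set $U \Subset M \setminus \{p\}$ is extendable, or has an almost Stein filling. Then $P_{\theta}$ is nonnegative on $M$, and $M$ is embeddable near $p$.
\end{corollary}

The rest of the paper is arranged as follows. Section~\ref{sec:prelim} fixes notation and states the results that we use from~\cite{Takeuchi}. In Section~\ref{sec:estimate}, we derive \eqref{eq:main-estimate} from the finiteness of the index. In Section~\ref{sec:sections}, we construct closed sections of the canonical bundle and prove Theorems~\ref{thm:local} and~\ref{thm:compactness}. Section~\ref{sec:fillings} contains the proofs of Theorem~\ref{thm:global} and Corollary~\ref{cor:removable}.

\section{Preliminaries} \label{sec:prelim}

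Throughout, $(M, T^{1,0}M)$ is a smooth strictly pseudoconvex CR three-manifold without boundary, and $\theta$ is a contact form with positive Levi form. Functions are complex-valued unless otherwise stated. We use admissible frames $(T, Z_{1}, Z_{\ob})$ whose dual frames satisfy $d\theta = \ii \, \theta^{1} \wedge \theta^{\ob}$, so that all indices can be written as subscripts. Subscripts after a comma denote Tanaka-Webster covariant derivatives, and the comma is dropped for functions. We write $A_{11}$ for the torsion and $\Scal$ for the scalar curvature. For a function $u$ and a $(1,0)$-form $\sigma = \sigma_{1} \theta^{1}$, we have
\begin{equation} \label{eq:commutators}
\begin{gathered}
	u_{1\ob} - u_{\ob 1} = \ii \, u_{0}, \qquad
	u_{01} - u_{10} = A_{11} u_{\ob}, \\
	\sigma_{1,1\ob} - \sigma_{1,\ob 1} = \ii \, \sigma_{1,0} + \Scal \cdot \sigma_{1};
\end{gathered}
\end{equation}
see~\cite[Section 2]{Lee}.

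The $L^{2}$ inner product $\ip{\cdot}{\cdot}$ and its norm $\norm{\cdot}$ are taken with respect to $\theta \wedge d\theta$, and $\norm{\cdot}_{s}$ denotes a Sobolev norm of order $s$. Set
\[
	\partial_{b} u = u_{1} \theta^{1}, \qquad
	\partial_{b}^{*} \sigma = - \sigma_{1,\ob}, \qquad
	\Bb u = \partial_{b}^{*} \partial_{b} u = - u_{1\ob}.
\]
The conjugate operators are $\dbb$, $\dbb^{*}$, and the Kohn Laplacian $\Box_{b}$. Hence \eqref{eq:main-estimate} is equivalent to
\begin{equation} \label{eq:conjugate-estimate}
	\norm{\partial_{b} u} \leq C \norm{\Bb u}, \qquad u \in C^{\infty}_{c}(U),
\end{equation}
which is the form that we use.

The map $\sigma \mapsto \theta \wedge \sigma$ identifies $(1,0)$-forms with sections of the \emph{canonical bundle}, and
\[
	d(\theta \wedge \sigma) = \ii \, (\partial_{b}^{*} \sigma) \, \theta \wedge d\theta.
\]
We write $\cK(U)$ for the space of smooth $(1,0)$-forms $\sigma$ on $U$ with $\partial_{b}^{*} \sigma = 0$, and call its elements \emph{closed sections}. Since
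\begin{equation} \label{eq:Leibniz}
	\partial_{b}^{*}(f \sigma) = f \partial_{b}^{*} \sigma - f_{\ob} \sigma_{1},
\end{equation}
the ratio of two closed sections is a CR function wherever the denominator is non-zero. On a hypersurface in $\C^{2}$, the closed sections correspond to the forms $f \, dz^{1} \wedge dz^{2}$ with $f$ a CR function.

The \emph{CR Paneitz operator} is
\[
	P_{\theta} u = (P_{1} u)_{,\ob}, \qquad
	P_{1} u = u_{\ob 1 1} + \ii \, A_{11} u_{\ob}.
\]
It is real and formally self-adjoint, so its nonnegativity can be tested on real functions. Following~\cite{Takeuchi}, put
\[
	\dcr u = \frac{\ii}{2} (u_{\ob} \theta^{\ob} - u_{1} \theta^{1}) + \frac{1}{2} (\Box_{b} u + \Bb u) \theta.
\]
By~\cite[Lemmas 3.1, 3.2, and 4.1]{Takeuchi}, this operator does not depend on $\theta$, and for real $u \in C^{\infty}_{c}(M)$,
\begin{equation} \label{eq:dc}
	\theta \wedge d \dcr u = 0, \qquad
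	\ip{P_{\theta} u}{u} = - \int_{M} \dcr u \wedge d \dcr u.
\end{equation}
In particular, $\ind(U)$ is a CR invariant of $U$. On a complex surface we set $d^{c} = (\ii/2)(\overline{\partial} - \partial)$.

\begin{theorem}[{\cite[Theorem 1.1]{Takeuchi}}] \label{thm:Takeuchi}
If $M$ is closed and admits a CR embedding into some $\C^{N}$, then $P_{\theta}$ is nonnegative on $M$.
\end{theorem}

\section{An estimate for the Kohn Laplacian} \label{sec:estimate}

We begin with the integrated Bochner formula of Chanillo, Chiu, and Yang~\cite{CCY}. Its proof is short, and we include it to fix the normalization.

\begin{lemma}
For $u \in C^{\infty}_{c}(M)$,
\begin{equation} \label{eq:Bochner}
	\norm{u_{11}}^{2} + \ip{P_{\theta} u}{u}
	= 2 \norm{\Bb u}^{2} - \int_{M} \Scal \cdot \abs{u_{1}}^{2} \, \theta \wedge d\theta.
\end{equation}
\end{lemma}

\begin{proof}
The first two identities in \eqref{eq:commutators} give $P_{1} u = u_{1\ob 1} - \ii \, u_{10}$. The third gives $u_{11\ob} = u_{1\ob 1} + \ii \, u_{10} + \Scal \cdot u_{1}$. Hence
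\[
	u_{11\ob} + P_{1} u = 2 u_{1\ob 1} + \Scal \cdot u_{1}.
\]
Multiply this by $- \overline{u_{1}}$ and integrate by parts.
\end{proof}

\begin{proposition} \label{prop:estimate}
If $U \Subset M$ is open and $\ind(U) < \infty$, then \eqref{eq:conjugate-estimate} holds on $U$.
\end{proposition}

\begin{proof}
Take a negative definite subspace of $C^{\infty}_{c}(U)$ of maximal dimension, and a basis $(e_{k})$ of it with $\ip{P_{\theta} e_{k}}{e_{l}} = - \delta_{kl}$. For $u \in C^{\infty}_{c}(U)$, the function $u' = u + \sum_{k} \ip{P_{\theta} u}{e_{k}} e_{k}$ satisfies $\ip{P_{\theta} u'}{e_{l}} = 0$ for all $l$. Maximality implies $\ip{P_{\theta} u'}{u'} \geq 0$, and so
\[
	\ip{P_{\theta} u}{u} \geq - \sum_{k} \abs{\ip{P_{\theta} u}{e_{k}}}^{2}.
\]
On the other hand, $\ip{P_{\theta} u}{e_{k}} = - \ip{\partial_{b} u}{(P_{1} e_{k}) \theta^{1}}$. Thus $\ip{P_{\theta} u}{u} \geq - C \norm{\partial_{b} u}^{2}$, and \eqref{eq:Bochner} yields
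\begin{equation} \label{eq:horizontal}
	\norm{u_{11}}^{2} + \norm{u_{1\ob}}^{2} \leq 3 \norm{\Bb u}^{2} + C \norm{\partial_{b} u}^{2}.
\end{equation}
The left-hand side contains both horizontal derivatives of $\partial_{b} u$. By H\"ormander's subelliptic estimate~\cite{Hormander67}, there is $\epsilon > 0$ such that
\[
	\norm{\partial_{b} u}_{\epsilon} \leq C (\norm{\Bb u} + \norm{\partial_{b} u}).
\]

Suppose that \eqref{eq:conjugate-estimate} fails. Then there are $u_{j} \in C^{\infty}_{c}(U)$ with $\norm{\partial_{b} u_{j}} = 1$ and $\norm{\Bb u_{j}} \to 0$. By Rellich's lemma, we may assume that $\partial_{b} u_{j}$ converges in $L^{2}$ to a form $\sigma$ of norm one. For each fixed $k$,
\[
	\ip{\sigma}{\partial_{b} u_{k}} = \lim_{j \to \infty} \ip{\Bb u_{j}}{u_{k}} = 0.
\]
Letting $k \to \infty$, we get $\sigma = 0$, a contradiction.
\end{proof}

We will use the estimate through its dual form.

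\begin{lemma} \label{lem:dual}
Assume that \eqref{eq:conjugate-estimate} holds on $U$ with constant $C$. For each smooth $(1,0)$-form $h$ with compact support in $U$, there is $v \in L^{2}(U)$ such that $\norm{v} \leq C \norm{h}$ and $\Bb v = \partial_{b}^{*} h$ in the sense of distributions on $U$.
\end{lemma}

\begin{proof}
The functional $\Bb u \mapsto \ip{\partial_{b} u}{h}$ is well-defined on $\Bb C^{\infty}_{c}(U) \subset L^{2}(U)$, and its norm is at most $C \norm{h}$. Let $v$ represent it. Then $\ip{\Bb u}{v} = \ip{u}{\partial_{b}^{*} h}$ for all $u \in C^{\infty}_{c}(U)$.
\end{proof}

\section{Closed sections of the canonical bundle} \label{sec:sections}

The function $v$ in Lemma~\ref{lem:dual} need not be smooth, but $\partial_{b} v$ is. The argument is due to Kohn~\cite{Kohn85}. We give it in the form that we need, which includes uniformity.

\begin{lemma} \label{lem:regularity}
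Let $U \subset M$ be open. If $v \in L^{2}(U)$ and $f = \Bb v$ is smooth on $U$, then $\partial_{b} v$ is smooth on $U$. For each compact set $K \subset U$ and each $m$, there are a compact set $K' \subset U$, an integer $m'$, and a constant $C$, all independent of $v$, such that
\[
	\norm{\partial_{b} v}_{C^{m}(K)} \leq C (\norm{f}_{C^{m'}(K')} + \norm{v}).
\]
For a sequence of structures converging as in Theorem~\ref{thm:compactness}, the same $K'$, $m'$, and $C$ serve for all large $j$.
\end{lemma}

\begin{proof}
It suffices to work in a coordinate ball with a fixed frame. After conjugating by the square root of the density, we may assume that the volume form is the Lebesgue measure. Then $\partial_{b}$ is a scalar operator $D$ with principal part $Z_{1}$, and $D^{*} D v = f$. The operators $D$ and $D^{*}$ are elliptic except at the real multiples of $\theta$. At the non-zero multiples of $\theta$, the real principal symbol of $[D^{*}, D]$ does not vanish, because $\theta([Z_{1}, Z_{\ob}]) \neq 0$. Therefore, for each non-zero covector $\xi$, one of the choices $B = D$ and $B = D^{*}$ has the following property: on a conic neighborhood $\Gamma$ of $\xi$, either $B$ is elliptic or $[B^{*}, B]$ has positive principal symbol.

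We take all pseudodifferential operators with compactly supported kernels, and fix a cutoff function $\zeta$ equal to one near the projections of these supports. Let $A$ and $A'$ be of order $s$ and microsupported in $\Gamma$, with $A'$ elliptic on the microsupport of $A$. We claim that
\begin{equation} \label{eq:bootstrap}
	\norm{A g}_{1/2} \leq C (\norm{A' B^{*} B g} + \norm{A' g} + \norm{\zeta g}_{-1}).
\end{equation}
First let $g$ be smooth, and put $\phi = A g$. We have
\begin{equation} \label{eq:Garding}
	\norm{\phi}_{1/2}^{2} + \norm{B^{*} \phi}^{2}
	\leq C (\norm{B \phi}^{2} + \norm{\phi}^{2} + \norm{\zeta g}_{-1}^{2}).
\end{equation}
This is clear in the elliptic case. In the other case, it follows from G\aa rding's inequality and the identity $\norm{B \phi}^{2} - \norm{B^{*} \phi}^{2} = \ip{[B^{*}, B] \phi}{\phi}$. Next, write
\[
	[B^{*} B, A] = B^{*} A_{1} + B A_{2} + A_{3},
\]
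where $A_{1} = [B, A]$, $A_{2} = [B^{*}, A]$, and $A_{3} = [A_{2}, B]$. These three operators are of order $s$, and their microsupports lie in that of $A$. Hence
\[
	\norm{B \phi}^{2}
	\leq (\norm{A B^{*} B g} + \norm{A_{3} g}) \norm{\phi}
	+ \norm{A_{1} g} \norm{B \phi} + \norm{A_{2} g} \norm{B^{*} \phi}.
\]
Inserting this into \eqref{eq:Garding} and absorbing $\norm{B \phi}$ and $\norm{B^{*} \phi}$, we obtain \eqref{eq:bootstrap}. For $g \in H^{-1}_{\mathrm{loc}}$, apply the same computation to $A$ composed with Friedrichs mollifiers, which form a bounded family of order $s$. This proves \eqref{eq:bootstrap} whenever its right-hand side is finite.

Now iterate \eqref{eq:bootstrap}, starting from $s = -1$ and shrinking the conic neighborhood at each step. If $B^{*} B g$ is smooth, we find that $g$ is microlocally in every Sobolev space at $\xi$, with the corresponding estimates. When $B = D$, we take $g = v$. When $B = D^{*}$, we take $g = D v$, for which $B^{*} B g = D f$. In both cases we obtain the required bounds for $D v$ near $\xi$. A finite microlocal partition of unity and the Sobolev embedding complete the proof for a fixed structure.

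For a convergent sequence, use the cones and the operators $A$, $A'$ chosen for the limit. The ellipticity or positivity on $\Gamma$ is uniform for large $j$, and each constant above involves only finitely many derivatives of the coefficients. This gives the last statement.
\end{proof}

We next recall the formal solutions used by Boutet de Monvel~\cite{BdM}.

\begin{lemma} \label{lem:formal}
Near any $p \in M$, there are smooth functions $z$, $w$ and a smooth $(1,0)$-form $\kappa$ such that:
\begin{enumerate}
\item[(i)] $\dbb z$, $\dbb w$, and $\partial_{b}^{*} \kappa$ vanish to infinite order at $p$, and $\kappa(p) \neq 0$;
\item[(ii)] $x = (\re z, \im z, \im w)$ is a coordinate system centered at $p$, and $w(p) = 0$;
\item[(iii)] $\re w \geq c \abs{x}^{2}$ for some $c > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve the equations as formal power series, with data on a non-characteristic surface through $p$, and apply Borel's lemma. This gives (i) and (ii), with $dz = \theta^{1}$ and $dw = - \ii \, \theta$ at $p$. By \eqref{eq:commutators}, we have $w_{1\ob} = 1$ and $w_{\ob 1} = 0$ at $p$. With $t = \im w$, it follows that
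\[
	\re w = a \abs{z}^{2} + \re(b_{1} z^{2} + b_{2} z t) + b_{3} t^{2} + O(\abs{x}^{3}),
\]
where $a > 0$ and $b_{3}$ is real. Replace $w$ with $w - b_{1} z^{2} + \ii \, b_{2} z w + (b_{3} - 1) w^{2}$. The new real part is $a \abs{z}^{2} + t^{2} + O(\abs{x}^{3})$, and (i) and (ii) are preserved.
\end{proof}

\begin{proposition} \label{prop:sections}
Assume that \eqref{eq:conjugate-estimate} holds on $U$. Let $p \in U$, and let $z$, $w$, $\kappa$ be as in Lemma~\ref{lem:formal}.
\begin{enumerate}
\item[(i)] For each $a \in \{1, z, w\}$, there are $\sigma^{a}_{\lambda} \in \cK(U)$, $\lambda \geq 1$, such that as $\lambda \to \infty$, the one-jet of $\sigma^{a}_{\lambda}$ at $p$ tends to that of $a \kappa$, and $\sigma^{a}_{\lambda}$ tends to zero at every point of $U \setminus \{p\}$.
\item[(ii)] There is a sequence in $\cK(U)$ that is uniformly bounded on each compact subset of $U$ and whose first derivatives at $p$ are unbounded.
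\end{enumerate}
\end{proposition}

\begin{proof}
Take $\chi \in C^{\infty}_{c}(U)$ equal to one near $p$ and supported where Lemma~\ref{lem:formal} applies. Set
\begin{equation} \label{eq:peak}
	h^{a}_{\lambda} = \chi a (2 e^{- \lambda w} - e^{- 2 \lambda w}) \kappa, \qquad
	h_{\lambda} = \chi e^{- \lambda w} \kappa,
\end{equation}
and let $h$ denote any one of these four families. Since $\abs{h} \leq C e^{- c \lambda \abs{x}^{2}}$, we have $\norm{h} \to 0$ as $\lambda \to \infty$. By \eqref{eq:Leibniz}, the function $\partial_{b}^{*} h$ and each of its derivatives are finite sums of terms $\lambda^{k} e^{- l \lambda w} r$, where $l \in \{1, 2\}$ and $r$ is independent of $\lambda$ and vanishes to infinite order at $p$. For every $N$, such a term is bounded by
\[
	C_{N} \lambda^{k} \abs{x}^{2N} e^{- c \lambda \abs{x}^{2}} = O(\lambda^{k - N}).
\]
Hence $\partial_{b}^{*} h \to 0$ in $C^{\infty}$.

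Let $v$ be the function given by Lemma~\ref{lem:dual}. Then $\norm{v} \to 0$, and Lemma~\ref{lem:regularity} shows that $\partial_{b} v$ is smooth and tends to zero in $C^{\infty}_{\mathrm{loc}}(U)$. Moreover, $h - \partial_{b} v \in \cK(U)$. It therefore suffices to check the stated properties for the forms \eqref{eq:peak} themselves. For (i), note that $2 e^{- \lambda w} - e^{- 2 \lambda w}$ has the same one-jet at $p$ as the constant $1$. For (ii), note that $h_{\lambda}$ is uniformly bounded and that its derivative at $p$ is $- \lambda \, dw \otimes \kappa + O(1)$.
\end{proof}

We are now ready to prove the criterion for local embeddability.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Assume (a). After a local holomorphic change of coordinates, the image of a small neighborhood of $p$ is strictly convex. A smaller neighborhood is then an open subset of a closed strictly convex hypersurface, and Theorem~\ref{thm:Takeuchi} gives (b). It is trivial that (b) implies (c), and Proposition~\ref{prop:estimate} shows that (c) implies (d).

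Assume (d), and take the sections in Proposition~\ref{prop:sections}(i). For large $\lambda$, the section $\sigma^{1}_{\lambda}$ is non-zero at $p$, so
\[
	F = (\sigma^{z}_{\lambda} / \sigma^{1}_{\lambda}, \ \sigma^{w}_{\lambda} / \sigma^{1}_{\lambda})
\]
is a smooth CR map near $p$. Its differential at $p$ tends to $(dz, dw)$, which is injective. Hence $F$ is an embedding near $p$ when $\lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compactness}]
Fix $p \in M$, and choose frames $Z_{1}^{j}$ near $p$ that converge smoothly to $Z_{1}$. We use them to regard $(1,0)$-forms for all the structures as functions. Take coordinates $(y^{1}, y^{2}, y^{3})$ centered at $p$ with $(\re Z_{1}) y^{1} = 1$ at $p$, and let $U$ be the coordinate ball of a small radius $r$. Integrating $(\re Z^{j}_{1})(y^{1} \abs{\sigma_{1}}^{2})$ by parts, we get
\[
	\norm{\sigma} \leq C r (\norm{\sigma_{1,1}} + \norm{\sigma_{1,\ob}} + \norm{\sigma})
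\]
for $\sigma$ supported in $U$ and for all large $j$. Since $P_{\theta_{j}} \geq 0$, formula \eqref{eq:Bochner} gives \eqref{eq:horizontal} with a uniform constant. Apply the last display to $\sigma = \partial_{b} u$, and fix $r$ small enough to absorb the terms $\norm{\partial_{b} u}$. Then \eqref{eq:conjugate-estimate} holds on $U$ with a constant independent of large $j$.

Let $h^{a}_{\lambda}$ be the forms \eqref{eq:peak} for the limit structure. Correcting them by Lemma~\ref{lem:dual} for the $j$-th structure, we obtain closed sections $\sigma^{a}_{\lambda, j}$ for that structure. For a closed ball $K \subset U$ centered at $p$, Lemma~\ref{lem:regularity} gives
\[
	\limsup_{j \to \infty} \norm{\sigma^{a}_{\lambda, j} - h^{a}_{\lambda}}_{C^{m}(K)}
	\leq C_{m} (\norm{\partial_{b}^{*} h^{a}_{\lambda}}_{C^{m'}} + \norm{h^{a}_{\lambda}}),
\]
where the right-hand side refers to the limit structure and tends to zero as $\lambda \to \infty$. Use this with $m = 1$ to fix $\lambda$ so that, for large $j$, the one-jet of $\sigma^{a}_{\lambda, j}$ at $p$ is as close as we wish to that of $a \kappa$. For this $\lambda$, the sections $\sigma^{a}_{\lambda, j}$ are bounded in every $C^{m}(K)$. Thus the CR maps
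\[
	F_{j} = (\sigma^{z}_{\lambda, j} / \sigma^{1}_{\lambda, j}, \ \sigma^{w}_{\lambda, j} / \sigma^{1}_{\lambda, j})
\]
are defined and bounded in $C^{\infty}$ on a fixed ball about $p$, and their differentials at $p$ are uniformly injective. On a smaller fixed ball $V$, they are uniformly bi-Lipschitz embeddings. The Arzel\`a-Ascoli theorem finishes the proof.
\end{proof}

\section{Almost Stein fillings} \label{sec:fillings}

We first construct fillings from the estimate. We use two classical results.

The first is Lewy's extension theorem~\cite{Lewy}; see also~\cite{Boggess}. Let $N \subset \C^{2}$ be a strictly pseudoconvex hypersurface, and let $p \in N$. Then $p$ has a neighborhood in the closed pseudoconvex side to which every smooth CR function $f$ on $N$ extends holomorphically. The extension is smooth up to $N$, is bounded by $\sup_{N} \abs{f}$, and is determined by its boundary values.

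The second is the theorem of Cartan, Thullen, and Oka~\cite[Section 5.4]{HormanderSCV}. Let $W$ be a connected complex surface whose points are separated by holomorphic functions, and let $\pi \colon W \to \C^{2}$ be locally biholomorphic. Then $W$ is an open subset of a connected Stein surface $Y$ to which all holomorphic functions on $W$ extend, and the extension of $\pi$ is locally biholomorphic. By the open mapping theorem, a locally uniformly bounded family on $W$ extends to such a family on $Y$.

\begin{proposition} \label{prop:filling}
Let $U \Subset U' \subset M$ be open sets, with $U$ connected, and assume that \eqref{eq:conjugate-estimate} holds on $U'$. Then $U$ has an almost Stein filling. If $M$ admits a CR immersion into $\C^{2}$, then the filling can be chosen to be Stein.
\end{proposition}

\begin{proof}
\emph{Step 1: A projective embedding.}
The one-jets at $p$ that satisfy $\partial_{b}^{*} \sigma (p) = 0$ form a three-dimensional space, spanned by the jets of $\kappa$, $z \kappa$, and $w \kappa$. A dense subspace of a finite-dimensional space is the whole space. Hence Proposition~\ref{prop:sections}(i) implies that $\cK(U')$ realizes all these jets, and also arbitrary values at any two distinct points. By compactness, some finite-dimensional subspace $\cV \subset \cK(U')$ realizes all such jets on a neighborhood of $\overline{U}$ and defines a CR embedding of this neighborhood into a projective space $\CP^{n}$.

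For $s_{0}, s_{1}, s_{2} \in \cV$, the expression
\[
	J = s_{0}^{3} \, d(s_{1} / s_{0}) \wedge d(s_{2} / s_{0})
\]
extends across the zeros of $s_{0}$ as a section of the fourth power of the canonical bundle. Up to a non-zero factor, it is the determinant of the three one-jets. Take a fourth section $s_{3} \in \cV$. In the space of quadruples of jets at a point, the equations $s_{0} J = 0$ and $s_{3} = 0$ define an algebraic set of real codimension four. Since $\dim M = 3$, Sard's theorem allows us to choose $s_{0}, \dots, s_{3}$ so that $s_{0} J$ and $s_{3}$ have no common zero on $\overline{U}$, and $s_{0} J \not\equiv 0$ on $U$.

\emph{Step 2: A collar.}
Near each point of $\overline{U}$, the image in $\CP^{n}$ is the graph of a CR map over a strictly pseudoconvex hypersurface in $\C^{2}$. By Lewy's theorem, it is locally the boundary of a complex surface on the pseudoconvex side. These germs are unique, so they patch along $\overline{U}$ to an embedded complex surface with boundary. Choose a product structure near $\overline{U}$ on this surface, and set
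\[
	\overline{X}_{0} = U \times [0, \delta), \qquad X_{0} = U \times (0, \delta).
\]
For small $\delta$, finitely many sets of the form $O \times [0, \delta)$ cover $\overline{X}_{0}$ and lie in neighborhoods given by Lewy's theorem. Every component of the intersection of two such sets meets the boundary, so the local extensions agree. Thus each $\sigma \in \cK(U')$ extends to a holomorphic two-form on $X_{0}$, smooth up to $U$. The extension is bounded by a constant times the supremum of $\abs{\sigma}$ on a fixed compact subset of $U'$. The extended sections of $\cV$ define the inclusion $\overline{X}_{0} \subset \CP^{n}$. Shrinking $\delta$, we may assume that $s_{0} J$ and $s_{3}$ have no common zero on $\overline{X}_{0}$. Then
\[
	G = s_{3}^{5} / (s_{0} J) \colon \overline{X}_{0} \to \CP^{1}
\]
is smooth, and holomorphic on $X_{0}$.

\emph{Step 3: Gluing in the envelope.}
The set $W = X_{0} \setminus \{s_{0} J = 0\}$ is connected, and $\pi = (s_{1} / s_{0}, s_{2} / s_{0})$ is locally biholomorphic on it. The functions $s / s_{0}$, $s \in \cV$, separate its points. Let $Y \supset W$ be its Stein envelope, and let $\overline{X}$ be the space obtained by gluing $\overline{X}_{0}$ and $Y$ along their common open subset $W$.

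We claim that $\overline{X}$ is Hausdorff. If not, some sequence in $W$ converges in $\overline{X}_{0}$ to a point $p \notin W$, and also converges in $Y$ to a point $q$. Since $G|_{W}$ extends to a holomorphic function on $Y$, it is bounded along this sequence. Hence $(s_{0} J)(p) \neq 0$, and so $p \in U$. Let $(\sigma_{k})$ be the sequence given by Proposition~\ref{prop:sections}(ii) at $p$, and put $f_{k} = \sigma_{k} / s_{0}$. These functions are locally uniformly bounded on $W$, and therefore on $Y$. By Cauchy's estimates, their first derivatives at $q$ with respect to the coordinates $\pi$ are bounded in $k$. By continuity along the sequence, these derivatives equal the corresponding derivatives at $p$. Thus $f_{k}(p)$ and $df_{k}(p)$ are bounded, which contradicts the choice of $\sigma_{k}$.

Consequently $\overline{X}$ is a complex surface with strictly pseudoconvex boundary $U$. The map $G$ extends holomorphically to its interior $X = X_{0} \cup Y$, and $G^{-1}(\C) = Y$ is Stein and dense.

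Finally, suppose that $(f^{1}, f^{2})$ is a CR immersion of $M$ into $\C^{2}$. Then we can include $s_{0} = df^{1} \wedge df^{2}$, $s_{1} = f^{1} s_{0}$, and $s_{2} = f^{2} s_{0}$ in $\cV$, and take $s_{3} = s_{0}$. For small $\delta$, the section $s_{0} J$ has no zeros, so $W = X_{0}$ and $X = Y$.
\end{proof}

We turn to the converse. Since a filling need not be compact, we will exhaust it by compact domains and control the error on the new part of the boundary. The next lemma is a reformulation of Theorem~\ref{thm:Takeuchi} suited to this purpose.

\begin{lemma} \label{lem:Stein}
Let $\Phi$ be a smooth strictly plurisubharmonic exhaustion function on a Stein surface $Y$, and let $t$ be a regular value of $\Phi$. For real $g \in C^{\infty}(Y)$, set $\beta = d d^{c} g$. Then
\[
	\int_{\Phi < t} \beta \wedge \beta \leq \int_{\Phi = t} \mu^{2} \, d^{c} \Phi \wedge d d^{c} \Phi,
	\qquad
	\mu = \frac{d\Phi \wedge d^{c} \Phi \wedge \beta}{d\Phi \wedge d^{c} \Phi \wedge d d^{c} \Phi}.
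\]
\end{lemma}

\begin{proof}
The hypersurface $N = \{\Phi = t\}$ is closed and embeddable, with contact form $\theta = d^{c} \Phi|_{N}$. Put $u = g|_{N}$. The forms $d^{c} g|_{N}$ and $\dcr u$ agree on $\ker \theta$, so their difference is a multiple of $\theta$. Applying $\theta \wedge d$ and using \eqref{eq:dc}, we see that this difference is $\mu \theta$. Stokes' theorem and \eqref{eq:dc} now give
\[
	\int_{\Phi < t} \beta \wedge \beta
	= \int_{N} (\dcr u + \mu \theta) \wedge d (\dcr u + \mu \theta)
	= - \ip{P_{\theta} u}{u} + \int_{N} \mu^{2} \, \theta \wedge d\theta.
\]
The first term on the right is nonpositive by Theorem~\ref{thm:Takeuchi}.
\end{proof}

\begin{proposition} \label{prop:nonnegative}
If $U$ has an almost Stein filling, then $P_{\theta}$ is nonnegative on $U$.
\end{proposition}

\begin{proof}
Let $(\overline{X}, G)$ be the filling, and put $Y = G^{-1}(\C)$. Fix a real $u \in C^{\infty}_{c}(U)$, and take $\chi \in C^{\infty}_{c}(U)$ equal to one near $\supp u$. Choose a collar over a neighborhood of $\supp \chi$ whose normal coordinate is a strictly plurisubharmonic defining function $\rho \in (- \delta_{0}, 0]$. We extend $\chi$ to be constant in $\rho$. For small $\delta_{1} > 0$, the function $\rho - \delta_{1} (1 - \chi)$ is still plurisubharmonic, after shrinking the collar if necessary. Fix $\delta > 0$ with $3 \delta < \min \{\delta_{0}, \delta_{1}\}$. A regularized maximum of this function and $- 2 \delta$, extended by a constant, is a bounded smooth plurisubharmonic function $\varphi$ on $X$. We may arrange that $\varphi = \rho$ where $\chi = 1$ and $\rho > - \delta$.

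Take a real extension $\widetilde{u}$ of $u$ whose support $S$ is a compact subset of $\overline{X}$ contained in the relative interior of $\{\chi = 1, \ \rho > - \delta\}$. By adding a multiple of $\rho$, we can achieve $d^{c} \widetilde{u}|_{U} = \dcr u$. Set $\beta = d d^{c} \widetilde{u}$ and $\omega = d d^{c} \rho$. It follows from \eqref{eq:dc} that
\begin{equation} \label{eq:extension}
	\int_{X} \beta \wedge \beta = - \ip{P_{\theta} u}{u}, \qquad
	d\rho \wedge d^{c} \rho \wedge \beta = O(\rho).
\end{equation}
For a real function $\Phi$, define a nonnegative four-form on $S$ by
\[
	e(\Phi) = \left( \frac{d\Phi \wedge d^{c} \Phi \wedge \beta}{d\Phi \wedge d^{c} \Phi \wedge \omega} \right)^{2}
	d\Phi \wedge d^{c} \Phi \wedge \omega,
\]
with the value zero where $d\Phi = 0$. It depends continuously on $d\Phi$ and satisfies $e(\Phi) \leq C \abs{d\Phi}^{2} \omega^{2}$.

Let $\psi \geq 0$ be a smooth strictly plurisubharmonic exhaustion function on $Y$, and put $\tau = \log (1 + \abs{G}^{2})$. For $0 < \epsilon, \eta \leq 1$, the function
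\[
	\Phi = \varphi + \epsilon \tau + \eta \psi
\]
is a strictly plurisubharmonic exhaustion function on $Y$, and $d d^{c} \Phi \geq \omega$ on $S \cap Y$. Fix a small $s > 0$, and integrate the inequality of Lemma~\ref{lem:Stein} over $t \in (- 2s, - s)$. By Sard's theorem and the coarea formula,
\begin{equation} \label{eq:averaged}
	\int_{S \cap Y} \ell_{s}(\Phi) \, \beta \wedge \beta
	\leq \int_{S \cap \{- 2s \leq \Phi \leq - s\}} e(\Phi),
\end{equation}
where $\ell_{s}(r) = \min \{s, \max \{- s - r, 0\}\}$. We now let $\eta$, $\epsilon$, and $s$ tend to zero, in this order.

Both integrals in \eqref{eq:averaged} are carried by the set
\[
	S \cap \{\rho \leq - s\} \cap \{\epsilon \tau \leq \delta\},
\]
which is compact in $Y$. On this set, $\Phi$ converges smoothly as $\eta \to 0$. The indicator function of a closed interval is upper semicontinuous, so Fatou's lemma shows that \eqref{eq:averaged} also holds for $\Phi = \rho + \epsilon \tau$.

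For this $\Phi$, on the same set,
\[
	\abs{d\Phi}^{2} \leq 2 \abs{d\rho}^{2} + 2 (1 + \delta)^{2} \frac{\abs{d\tau}^{2}}{(1 + \tau)^{2}}.
\]
The right-hand side is integrable on the compact subset $S \cap \{\rho \leq - s\}$ of $X$. Indeed, near a point of $G^{-1}(\infty)$, put $F = 1 / G$. Then the last quotient is bounded by a constant times
\[
	\frac{\abs{dF}^{2}}{\abs{F}^{2} (\log \abs{F}^{2})^{2}}.
\]
Off $\{F = 0\}$, this is a constant multiple of the trace of $d d^{c}$ of the plurisubharmonic function $- \log (- \log \abs{F}^{2})$, and hence it is locally integrable. Since $G^{-1}(\infty)$ has measure zero, we can let $\epsilon \to 0$ and obtain
\[
	\int_{S} \ell_{s}(\rho) \, \beta \wedge \beta
	\leq \int_{S \cap \{- 2s \leq \rho \leq - s\}} e(\rho).
\]

By \eqref{eq:extension}, we have $e(\rho) = O(\rho^{2})$, so the right-hand side is $O(s^{3})$. Dividing by $s$ and letting $s \to 0$, we conclude that $\int_{X} \beta \wedge \beta \leq 0$. Therefore $\ip{P_{\theta} u}{u} \geq 0$.
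\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
We may assume that $M$ is connected. Proposition~\ref{prop:nonnegative} shows that (a) implies (b). It is trivial that (b) implies (c), and Proposition~\ref{prop:estimate} shows that (c) implies (d). Assume (d). Any open set $U \Subset M$ lies in a connected open set $U_{1} \Subset M$, which has an almost Stein filling by Proposition~\ref{prop:filling}. Removing $U_{1} \setminus U$ from the boundary gives a filling of $U$. This proves (a), and the last statement follows in the same way.
\end{proof}

It remains to show that a point is negligible for the Hermitian form of $P_{\theta}$.

\begin{proof}[Proof of Corollary~\ref{cor:removable}]
By Theorem~\ref{thm:Takeuchi} and Proposition~\ref{prop:nonnegative}, the operator $P_{\theta}$ is nonnegative on $M \setminus \{p\}$. Take Darboux coordinates $(x, y, t)$ centered at $p$, in which $\theta = dt + x \, dy - y \, dx$, and set $r = ((x^{2} + y^{2})^{2} + t^{2})^{1/4}$. The first and second horizontal derivatives of $\log r$ are $O(r^{-1})$ and $O(r^{-2})$, respectively, and the volume of $\{r < a\}$ is a constant times $a^{4}$.

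Choose a smooth function $\gamma$ on $\mathbb{R}$ equal to one on $(- \infty, 1]$ and to zero on $[2, \infty)$. For large $k$, put $\gamma_{k} = \gamma(- k^{-1} \log r)$, extended by one away from $p$. Then $\gamma_{k}$ vanishes near $p$. The squared $L^{2}$ norms of its first and second horizontal derivatives are bounded by
\[
	C k^{-2} \int_{e^{-2k} < r < e^{-k}} r^{-4} \, \theta \wedge d\theta = O(k^{-1}).
\]
Hence, for $u \in C^{\infty}_{c}(M)$, the functions $\gamma_{k} u$ converge to $u$ in $L^{2}$ together with their horizontal derivatives up to order two. Formula \eqref{eq:Bochner} expresses $\ip{P_{\theta} u}{u}$ in terms of these derivatives only, and so
\[
	\ip{P_{\theta} u}{u} = \lim_{k \to \infty} \ip{P_{\theta} (\gamma_{k} u)}{\gamma_{k} u} \geq 0.
\]
Theorem~\ref{thm:local} now gives an embedding near $p$.
\end{proof}

\end{document}
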